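# Sparser concentrators, the sharp Whitney constant of the cube, and the Kalton–Roberts constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(6m,4m,3m,4.9)$-concentrators exist for all large $m$. This improves the value $5.05$ of Bondarenko, Prymak and Radchenko and proves their conjecture that $5$ is attainable. By different methods, we show that the Whitney constants for affine approximation on cubes have supremum exactly $2$, which proves a conjecture of Brudnyi and Kalton. We also show that the weak Kalton constant equals $3$, and that the Kalton–Roberts constant is less than $7/2$.

## 1. Results

An *$(n,p,q,r)$-concentrator* is a bipartite graph with $n$ inputs, $p$ outputs and at most $rn$ edges, in which every set of at most $q$ inputs can be matched into the outputs. Pippenger [P] proved that $(6m,4m,3m,6)$-concentrators exist. Bondarenko, Prymak and Radchenko [BPR] reduced $6$ to $5.05$ for large $m$, which to our knowledge is the best previous value. They conjectured that $5$ is possible [BPR, Remark 2.2].

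**Theorem 1.** *For every sufficiently large $m$ there is a $(6m,4m,3m,4.9)$-concentrator.*

The purpose of these graphs in [BPR] was to bound several approximation constants. All distances below are uniform. The *Whitney constant* $w_2(d)$ is the supremum of the distance to the affine functions, over all continuous $f$ on a $d$-dimensional cube such that
$$|f(x)+f(y)-2f((x+y)/2)|\le1\quad\text{for all }x,y .$$

For a real function $f$ on an algebra of sets, put
$$\partial f(A,B)=f(A)+f(B)-f(A\cup B)-f(A\cap B).$$
A set function is *affine* if it is a finitely additive function plus a constant.

- The *Kalton–Roberts constant* $K$ is the supremum of the distance to the additive functions, over all $f$ with $f(\emptyset)=0$ and $|\partial f|\le1$ on disjoint pairs.
- The *weak Kalton constant* $K_w$ is the supremum, over the same $f$, of the distance to the affine functions.
- The *strong Kalton constant* $K_s$ is the supremum of the distance to the affine functions, over all $f$ with $|\partial f|\le1$ on all pairs.

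**Theorem 2.** *We have $w_2(d)\le2$ for every $d$, and $\lim_{d\to\infty}w_2(d)=2$.*

**Theorem 3.** *We have $K<7/2$, $K_w=3$, and $3/2\le K_s\le2$.*

The inequality $w_2(d)\le 2$ is Conjecture 3 of Brudnyi and Kalton [BK]. The earlier bounds compare with ours as follows.

| Constant | Earlier upper bounds | Best previous upper bound | This paper |
|---|---|---|---|
| $\sup_d w_2(d)$ | $802$ [BK], $73$ [BPR] | $26.3$ | $=2$ |
| $K$ | $44.5$ [KR], $38.8$ [BPR] | $18.70835$ [HK] | $<3.5$ |
| $K_w$ | $38.8$ [BPR] | $23.82$ [FFT] | $=3$ |
| $K_s$ | $35.8$ [BPR] | $12.65$ [FFT] | in $[1.5,2]$ |

The value $26.3$ follows from [FFT] and the argument of [BPR], which gives $w_2(d)\le2K_s+1$. The known lower bounds for the set-function constants were $K\ge3$ [GGK], and $K_w\ge3/2$ and $K_s\ge1$ [FFT]. We do not determine $K$, $K_s$, or the optimal degree in Theorem 1.

**Sources of the methods.** Theorem 1 uses the random graph model of [P, BPR]. We count only locally optimal obstructions, a device familiar from random satisfiability [KKKS]. Splitting and recombining sets along matchings is due to Kalton and Roberts [KR]. Dual certificates of best approximation were used in [BK, FFT, HK], and [HK] takes complements to equalize point frequencies, as we do. Lemma 4 uses a recursive distributional equation of the kind surveyed in [AB].

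## 2. Proof of Theorem 1

Let $N=\lfloor29.4m\rfloor$. Take

- $30m-N$ inputs of degree $4$ and $N-24m$ inputs of degree $5$;
- $32m-N$ outputs of degree $7$ and $N-28m$ outputs of degree $8$.

Up to $O(1)$, these four numbers are $0.6m$, $5.4m$, $2.6m$ and $1.4m$. Number the outputs $1,\dots,4m$. Join the $N$ input half-edges to the $N$ output half-edges by a uniformly random bijection. Parallel edges can be merged at the end.

For a set $B$ of outputs, call an input *inner* if all its edges go to $B$, and let $e(B)$ be the number of inner inputs. Call $B$ *bad* if $1\le|B|\le3m$ and $e(B)\ge|B|$. By Hall's theorem, it suffices to show that with probability tending to $1$ there is no bad set.

### Small sets

For large $m$, the expected number of bad sets of size $k\le m$ is at most
$$\binom{4m}{k}\binom{6m}{k}\Big(\frac{8k}{N}\Big)^{4k}\le\big(0.98\,(k/m)^2\big)^k,$$
because $24e^2(8/29.4)^4<0.973$. The sum over $k\le m$ tends to $0$ by dominated convergence.

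### A locally optimal bad set

Suppose that the smallest size $k$ of a bad set satisfies $m<k\le3m$. Among the $k$-sets maximizing $e(B)$, choose $B$ with the least sum of elements. Deleting an output destroys at most $8$ inner inputs, so the minimality of $k$ gives
$$k\le e(B)\le k+6. \tag{1}$$

Let $C$ be the set of outputs outside $B$, and let $\ell=\tau N$ be the number of half-edges at $C$. Both $B$ and $C$ have at least $m$ elements, so $0.238\le\tau\le0.762$.

Call an input *private* if exactly one of its edges goes to $C$. Let $B_0$ be the set of outputs in $B$ with at most two edges to inner inputs. Let $C_0$ be the set of outputs in $C$ with at least two edges to private inputs.

If $i\in B_0$ and $j\in C_0$ have no common neighbour, then replacing $i$ by $j$ does not decrease $e(B)$. Hence $i<j$. An output shares a neighbour with at most $32$ other outputs. Taking $r=\max(B_0\cup\{0\})$, we obtain a set $S$ of at most $32$ outputs such that
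$$B_0\text{ has no element}>r,\qquad C_0\setminus S\text{ has no element}<r. \tag{2}$$
There are only polynomially many choices of $(\ell,r,S)$.

### Counting

Fix $\ell$ and parameters $x,y>0$, $w\ge z\ge1$ and $0<\lambda\le1$. Put
$$I_d=z+\lambda dx+\sum_{j=2}^d\binom djx^j,\qquad O_d=1+wy^d .$$

For fixed $C$, the set $R$ of input half-edges joined to $C$ is a uniformly random $\ell$-subset. The probability of having at least $k$ inner inputs and at most $0.06\ell$ private inputs is therefore at most
$$\binom N\ell^{-1}x^{-\ell}z^{-k}\lambda^{-0.06\ell}\,I_4^{30m-N}I_5^{N-24m}. \tag{3}$$
When $\lambda=1$, this bound holds without the condition on private inputs.

Since $k=4m-|C|$ and $|C|\ge m$, we have $z^{-k}\le z^{-3m}w^{|C|-m}$. Summing over the sets $C$ with $\ell$ half-edges gives
$$\sum_Cw^{|C|}\le y^{-\ell}O_7^{32m-N}O_8^{N-28m}. \tag{4}$$
Also $\binom N\ell\ge e^{NH(\tau)}/(N+1)$, where $H(\tau)=-\tau\ln\tau-(1-\tau)\ln(1-\tau)$. Thus the sum of (3) over the relevant $C$ is at most $m^{O(1)}e^{mG(\tau)}$, where
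$$G(\tau)=c-29.4\big(\kappa\tau+H(\tau)\big),\qquad \kappa=\ln(xy\lambda^{0.06}),$$
$$c=2.6\ln O_7+1.4\ln O_8+0.6\ln I_4+5.4\ln I_5-\ln w-3\ln z .$$

We distinguish four cases:

1. $\tau\le0.253$, with more than $0.06\ell$ private inputs;
2. $\tau\le0.253$, with at most $0.06\ell$ private inputs;
3. $0.253\le\tau\le0.45$;
4. $\tau\ge0.45$.

### The gain in Case 1

Fix $r,S,C$, and condition on a set $R$ consistent with (1) and with Case 1. The half-edges at $B$ leading to inner inputs form a uniformly random subset of prescribed density. For large $m$ this density is at most
$$\frac{5(3m+6)}{0.747N}<0.684 .$$
Independently, the half-edges at $C$ leading to private inputs form a uniformly random subset of prescribed density greater than $0.06$.

A uniformly random subset of density $q$, in a set of size at most $N$, is a Bernoulli($q$) subset conditioned on its most likely size. That size has probability at least $1/(N+1)$. So, at the cost of a factor $(N+1)^2$, we may treat the half-edges as independent.

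In the probability of (2), an output of degree $d$ then contributes a factor at most $\beta_d$ if it lies in $B$ above $r$, and at most $\gamma_d$ if it lies in $C\setminus S$ below $r$. Here
$$\beta_d=\mathbb P(\mathrm{Bin}(d,0.684)\ge3),\qquad \gamma_d=\mathbb P(\mathrm{Bin}(d,0.06)\le1).$$
Inserting these factors in (4), we may replace $O_d$ in Case 1 by
$$\max(\beta_d+wy^d,\ 1+\gamma_dwy^d).$$
The outputs in $S\cup\{r\}$ change the bound only by a constant factor.

We have $\beta_7<0.97$, $\beta_8<0.9852$, $\gamma_7<0.9383$ and $\gamma_8<0.921$. In Case 1 we will take $wy^7=0.48$ and $wy^8=0.18$. In that case we may therefore compute $c$ with
$$O_7=1.4504,\qquad O_8=1.1658 .$$

### Choice of parameters

We use the following parameters. Each row satisfies $w\ge z$.

| Case | $x$ | $y$ | $wy^7$ | $z$ | $\lambda$ |
|---|---|---|---|---|---|
| 1 | 0.87 | 0.375 | 0.48 | 20.5 | 1 |
| 2 | 0.7 | 0.49 | 0.42 | 10.5 | 0.45 |
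| 3 | 1 | 0.55 | 0.45 | 29 | 1 |
| 4 | 4 | 0.4 | 2 | 1000 | 1 |

Since $G$ is convex, only the endpoints of each interval need checking. To the displayed precision,
$$H(0.238)=H(0.762)=0.548764,\quad H(0.253)=0.565607,\quad H(0.45)=0.688139,$$
and substitution gives the following values.

| Case | $c$ | $\kappa$ | Interval | $G$ at the endpoints |
|---|---|---|---|---|
| 1 | 8.29316 | −1.120091 | [0.238, 0.253] | −0.0030, −0.0042 |
| 2 | 8.30454 | −1.117935 | [0.238, 0.253] | −0.0067, −0.0089 |
| 3 | 12.16740 | −0.597837 | [0.253, 0.45] | −0.0146, −0.1545 |
| 4 | 25.23716 | 0.470004 | [0.45, 0.762] | −1.2123, −1.4259 |

Thus $G<-0.002$ in every case. The probability that the smallest bad set has size in $(m,3m]$ is at most $m^{O(1)}e^{-0.002m}$. This proves Theorem 1. ∎

## 3. The bounds $w_2(d)\le2$ and $K_s\le2$

We use two standard reductions, here and in Section 4.

First, upper bounds for $K$, $K_w$ and $K_s$ need only be proved on finite algebras, that is, on power sets of finite sets. Indeed, additivity and affinity are given by closed conditions, each involving finitely many sets. Compactness of $\prod_A[f(A)-M,f(A)+M]$ therefore transfers a bound $M$ from finite subalgebras to the whole algebra.

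Second, let $f$ be continuous on a compact metric space $\Omega$, at distance $M>0$ from a subspace $\mathcal L\subset C(\Omega)$. The Hahn–Banach and Riesz theorems give a random pair $(\varepsilon,Y)\in\{\pm1\}\times\Omega$ such that
$$\mathbb E\,\varepsilon f(Y)=M,\qquad \mathbb E\,\varepsilon L(Y)=0\quad(L\in\mathcal L). \tag{5}$$

A random vector $S$ is *symmetric* if $S$ and $-S$ have the same law.

**Lemma 4.** *Let $X$ be a random vector in $\{\pm1\}^n$ with $\mathbb EX=0$. On an extension of the probability space, $X=S_1+S_2+S_3$, where each $S_i$ is a symmetric random vector in $\{\pm1\}^n$.*

*Proof.* For $a,b\in[0,1]^n$, define $\Phi_X(a,b)$ coordinatewise. Its $u$-th coordinate is $\max(a_u,b_u)$ if $X_u=1$, and $\min(a_u,b_u)$ if $X_u=-1$.

Let $\mathcal P$ be the set of probability measures on $[0,1]^n$ whose one-dimensional marginals are uniform. It is nonempty, convex and weakly compact. For $\pi\in\mathcal P$, let $T\pi$ be the law of $\Phi_X(Z,Z')$, where $X,Z,Z'$ are independent and $Z,Z'$ have law $\pi$. Each marginal of $T\pi$ has distribution function
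$$\tfrac12t^2+\tfrac12(2t-t^2)=t .$$
So $T$ maps $\mathcal P$ to itself. It is weakly continuous, and the Schauder–Tychonoff theorem gives a fixed point $\pi$.

Take $Z_1,Z_2,Z_3$ with law $\pi$, independent of each other and of $X$. For $\{i,j,k\}=\{1,2,3\}$, define coordinatewise
$$S_i=\operatorname{sign}\big(\Phi_X(Z_j,Z_k)-Z_i\big).$$
The two vectors being subtracted are independent and both have law $\pi$. Hence $S_i$ is symmetric.

In each coordinate $u$, the three numbers $(Z_i)_u$ are almost surely distinct. If $X_u=1$, then $(S_i)_u=-1$ for the largest of them and $+1$ for the other two. If $X_u=-1$, then $(S_i)_u=+1$ for the smallest and $-1$ for the other two. In both cases the sum is $X_u$. ∎

**Proposition 5.** *Let $\Omega$ be $\{\pm1\}^d$ or $[-1,1]^d$. Suppose that $f\in C(\Omega)$ satisfies*
$$|f(a)+f(b)-f(a')-f(b')|\le2\quad\text{whenever }a+b=a'+b'. \tag{6}$$
*Then $f$ is within distance $2$ of an affine function.*

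*Proof.* Take $(\varepsilon,Y)$ as in (5), with $\mathcal L$ the affine functions. Then $X=(\varepsilon,\varepsilon Y)$ has mean zero. The function $F(s,x)=sf(sx)$ on $\{\pm1\}\times\Omega$ is odd, and $\mathbb EF(X)=M$.

Any four points of $\{\pm1\}\times\Omega$ with sum zero have, in some order, the form
$$(1,a),\ (1,b),\ (-1,-a'),\ (-1,-b'),\qquad a+b=a'+b'.$$
By (6), the sum of their $F$-values has absolute value at most $2$.

If $\Omega=\{\pm1\}^d$, apply this to the points $-X,S_1,S_2,S_3$ from Lemma 4. Symmetry gives $\mathbb EF(S_i)=0$, so $M\le2$.

Now let $\Omega=[-1,1]^d$. Conditionally on $(\varepsilon,Y)$, choose independent $Y^1,\dots,Y^k\in\{\pm1\}^d$ with mean $Y$, and let $\bar Y_k$ be their average. Apply Lemma 4 to $(\varepsilon,\varepsilon Y^1,\dots,\varepsilon Y^k)$ and average the $k$ blocks. This expresses $(\varepsilon,\varepsilon\bar Y_k)$ as a sum of three symmetric random vectors in $\{\pm1\}\times\Omega$. As before, $\mathbb E\,\varepsilon f(\bar Y_k)\le2$. Since $\bar Y_k\to Y$ in probability and $f$ is continuous and bounded, $M\le2$. ∎

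In the Whitney problem, (6) follows by comparing both pairs with their common midpoint. Hence $w_2(d)\le2$.

For set functions, $1_A+1_B=1_{A'}+1_{B'}$ implies that the two pairs have the same union and the same intersection. So $|\partial f|\le1$ on all pairs implies (6). Hence $K_s\le2$.

## 4. The bounds $K_w\le3$ and $K<7/2$

Earlier proofs use graphs in which *every* sufficiently small set of inputs can be matched. We instead fix the ground set and let the graph grow. Each point of the ground set then needs only an almost perfect matching in one random graph.

### Almost perfect matchings

We use the following theorem of Bordenave, Lelarge and Salez [BLS, Theorem 2]. Suppose that a sequence of finite graphs converges locally to the unimodular Galton–Watson tree whose degree distribution has finite mean and generating function $g$. Then the proportion of vertices missed by a maximum matching tends to $\max_{[0,1]}D$, where
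$$D(x)=(1-x)g'(x)+g(x)+g\big(1-g'(x)/g'(1)\big)-1 .$$

In the *bipartite configuration model*, prescribed left and right half-edges are joined by a uniformly random bijection. Suppose the degrees are bounded and both sides have the same limiting degree distribution. It is standard that the graph then converges locally, in probability, to the corresponding tree. So the formula above holds in probability.

**Lemma 6.** *Consider a bipartite configuration model with degrees $2,3,4$. Suppose that on each side the proportions of half-edges at vertices of these degrees tend to $a,b,c>0$, respectively. If $ac<(b+c)^2$, then the proportion of vertices missed by a maximum matching tends to $0$ in probability.*

*Proof.* Put $\varphi(x)=g'(x)/g'(1)=ax+bx^2+cx^3$ and $T=1-\varphi$. Then
$$D(0)=D(1)=0,\qquad D'(x)=g''(x)\big(T(T(x))-x\big).$$
Since $a+b+c=1$,
$$(T\circ T)'(0)=a(1+b+2c)=1-(b+c)^2+ac<1 .$$
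So $D$ is negative just to the right of $0$. If $D$ were positive somewhere, it would have two critical points in $(0,1)$. The decreasing map $T$ has only one fixed point, so there would be distinct $x,y\in(0,1)$ with $T(x)=y$ and $T(y)=x$.

Put $\sigma=x+y$ and $\pi=xy$. The polynomial $\varphi(w)-w$ equals $1-\sigma$ at both $x$ and $y$. It is negative on $(0,1)$, so $\sigma>1$. Its remainder modulo $w^2-\sigma w+\pi$ is
$$\big[(\sigma-1)(b+c+c\sigma)-c\pi\big]w-\pi(b+c\sigma).$$
Hence $c\pi=(\sigma-1)(b+c+c\sigma)$ and $\pi(b+c\sigma)=\sigma-1$. These equations give
$$c=(b+c\sigma)(b+c+c\sigma)>(b+c)(b+2c)=(b+c)^2+c-ac>c,$$
a contradiction. Thus $\max D=0$. ∎

### The main estimate

Partitions below may have empty parts.

**Proposition 7.** *Let $V$ be finite. Suppose that $F:2^V\to\mathbb R$ satisfies $F(A^c)=-F(A)$ and*
$$|F(A)+F(B)+F(C)|\le1\quad\text{for every partition }V=A\sqcup B\sqcup C. \tag{7}$$
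*Let $X$ be a random subset of $V$ with $\mathbb P(u\in X)=\alpha\le1/2$ for all $u\in V$, and put $\beta=1-\alpha$. Then*
$$|\mathbb EF(X)|\le3+\tfrac83\beta\big(\sqrt{\alpha\beta}-\alpha\big).$$

*Proof.* If $\alpha=0$, apply (7) to $\emptyset,\emptyset,V$. Otherwise fix $t>\frac43\beta(\sqrt{\alpha\beta}-\alpha)$. Let $n\to\infty$, and put $n_-=\lfloor\alpha n\rfloor$ and $n_+=n-n_-$. All $o(n)$ terms below are in probability.

Arrange half-edges in groups as follows.

- On the left, take $n_+$ quadruples and $\lfloor tn\rfloor$ triples.
- On the right, take $n_-$ quadruples, $\lfloor tn\rfloor$ triples and $2(n_+-n_-)$ pairs.

The two sides have equally many half-edges. Join them by a uniformly random bijection. Label each left quadruple with a copy of $X$ and each right quadruple with a copy of $X^c$. All these choices are independent.

For each $u\in V$, define a graph $G_u$ on this common edge set. Each pair and each triple is a vertex. A quadruple is a single vertex if its label contains $u$. Otherwise it forms two vertices, one from its first two half-edges and one from its last two.

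Given the labels, $G_u$ is a bipartite configuration model. On each side, the numbers of vertices of degrees $2,3,4$ are
$$2\beta^2n+o(n),\qquad tn+o(n),\qquad \alpha\beta n+o(n).$$
On the right this uses $2\alpha^2+2(\beta-\alpha)=2\beta^2$. Thus $(a,b,c)$ is proportional to $(4\beta^2,3t,4\alpha\beta)$, and the choice of $t$ says exactly that $ac<(b+c)^2$. By Lemma 6, $G_u$ has a matching $\mathcal M_u$ missing $o(n)$ vertices.

For each edge $e$, put $W_e=\{u:e\in\mathcal M_u\}$. Call a group *good* if, for every $u$, all its vertices in $G_u$ are covered by $\mathcal M_u$. Since $V$ is fixed and finite, all but $o(n)$ groups are good.

At a good pair or triple, the sets $W_e$ partition $V$. Their $F$-values sum to $0$ for a pair, and to at most $1$ in absolute value for a triple.

Consider a good quadruple with label $Y$ and edge sets $W_1,\dots,W_4$. Put $Y_1=(W_1\cup W_2)^c$ and $Y_2=(W_3\cup W_4)^c$. A point of $Y$ lies in exactly one $W_i$. A point outside $Y$ lies in exactly one of $W_1,W_2$ and in exactly one of $W_3,W_4$. Hence
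$$(W_1,W_2,Y_1),\qquad(W_3,W_4,Y_2),\qquad(Y_1,Y_2,Y^c)$$
are partitions of $V$. Adding the sums in (7) for the first two and subtracting the sum for the third gives
$$\Big|F(Y)+\sum_{i=1}^4F(W_i)\Big|\le3 .$$

Let $\Sigma=\sum_eF(W_e)$. Sum these estimates on each side, using the boundedness of $F$ for the groups that are not good. The law of large numbers gives
$$|n_+\mathbb EF(X)+\Sigma|\le3n_++tn+o(n),$$
$$|-n_-\mathbb EF(X)+\Sigma|\le3n_-+tn+o(n).$$
Subtracting yields $|\mathbb EF(X)|\le3+2t$. Now let $t$ decrease to its lower limit. ∎

### Application to set functions

Let $U$ be finite. Let $f:2^U\to\mathbb R$ satisfy $f(\emptyset)=0$ and $|\partial f|\le1$ on disjoint pairs. Add a new point to form $V=U\cup\{*\}$, and define
$$F(A)=\begin{cases}f(A),&*\notin A,\\-f(V\setminus A),&*\in A.\end{cases}$$
Then $F(A^c)=-F(A)$. For a partition with $*\in C$, the sum in (7) equals $f(A)+f(B)-f(A\cup B)$. So (7) holds.

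Let $M$ be the distance from $f$ to the additive functions, and take $(\varepsilon,Y)$ as in (5). Put $X=Y$ if $\varepsilon=1$, and $X=V\setminus Y$ if $\varepsilon=-1$. Then $\mathbb EF(X)=M$, and for every $u\in V$,
$$\mathbb P(u\in X)=\mathbb E\,\varepsilon1_Y(u)+\mathbb P(\varepsilon=-1)=\mathbb P(\varepsilon=-1).$$
After replacing $X$ by $X^c$ if necessary, Proposition 7 applies. With $\rho=\sqrt{\alpha/\beta}$, it gives
$$K\le3+\frac83\max_{0\le\rho\le1}\frac{\rho(1-\rho)}{(1+\rho^2)^2}<\frac72 .$$
The last inequality holds because
$$3(1+\rho^2)^2-16\rho(1-\rho)\ge22\rho^2-16\rho+3>0 .$$

For affine approximation, (5) also gives $\mathbb E\varepsilon=0$. Then $\alpha=1/2$, and Proposition 7 gives $K_w\le3$.

## 5. Lower bounds

Let $J$ be large, let $n=2^{J+1}$, and put
$$U=\Big\{u\in\{\pm1\}^{2n}:\sum_iu_i=0\Big\}.$$
For $I\subset\{1,\dots,2n\}$, let $U_I=\{u\in U:u_i=1\text{ for all }i\in I\}$. This set is nonempty when $|I|\le n$. For $x\in\mathbb R^U$ and $0\le j\le J$, define
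$$p_j(x)=\min_{|I|\le2^j}\ \max_{u\in U_I}x(u),\qquad p=\frac1J\sum_{j=0}^{J-1}p_j .$$
These functions are monotone, positively homogeneous and $1$-Lipschitz in the supremum norm. They also commute with adding constants.

Taking unions of index sets shows that $p_{j+1}(x+y)\le p_j(x)+p_j(y)$. Averaging over $j$ gives
$$p(x+y)\le p(x)+p(y)+\frac2J\|x+y\|_\infty. \tag{8}$$

### The bounds $K_w\ge3$ and $K_s\ge3/2$

For $A\subset U$ and $j<J$, call $A$ *$j$-null* if $p_j(1_A)=0$. Otherwise $p_j(1_A)=1$. A $j$-null set is null at all later levels, and three $j$-null sets cannot cover $U$. Put
$$\psi_j(A)=p_j(1_A)-p_j(1_{A^c}),\qquad \psi=\frac1J\sum_{j<J}\psi_j .$$

For a partition $(A,B,C)$ of $U$, consider $\psi_j(A)+\psi_j(B)+\psi_j(C)$. It equals $0$ if no part is $j$-null. Otherwise it equals $-1$, except that it equals $-2$ when two parts are $j$-null and their union is not. The exception occurs for at most one $j$, since that union is null at all later levels. Consequently
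$$-1-1/J\le\psi(A)+\psi(B)+\psi(C)\le0, \tag{9}$$
and the sum is at most $-1$ if some part is $0$-null.

Let $X_i=\{u:u_i=1\}$. Define $h(X_i)=1$ and $h(X_i^c)=-1$ for every $i$, and $h=0$ on all other sets. Writing $-A=\{-u:u\in A\}$, put
$$f(A)=\psi(A)-\psi(-A)+h(A).$$
Then $f(\emptyset)=0$, $f(A^c)=-f(A)$ and $f(X_i)=3$.

We claim that $|f(A)+f(B)+f(C)|\le1+1/J$ for every partition. If $h$ vanishes on all three parts, this follows from (9).

Otherwise some part is $X_i$ or $X_i^c$. Both the partition and its negative then have a part inside the $0$-null set $X_i^c$. So the $\psi$-terms contribute at most $1/J$ in absolute value. The $h$-terms contribute at most $1$, because two sets in the support of $h$ are disjoint only when they are complementary. This proves the claim.

Thus $|\partial f|\le1+1/J$ on disjoint pairs. Each point of $U$ lies in exactly half of the sets $X_i$, so every affine $L$ satisfies $\sum_i(L(X_i)-L(X_i^c))=0$. Since $f(X_i)-f(X_i^c)=6$, the distance from $f$ to $L$ is at least $3$. Letting $J\to\infty$ gives $K_w\ge3$.

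Finally, for any set function $f$,
$$\partial f(A,B)=\partial f(A,B\setminus A)-\partial f(A\cap B,B\setminus A).$$
Hence $K_w\le2K_s$, as observed in [FFT], and so $K_s\ge3/2$. This completes the proof of Theorem 3. ∎

### Sharpness of the Whitney bound

Work on the cube $Q=[-1,1]^U$. Put $\epsilon=4/J$ and $\delta=\sqrt\epsilon$, with $J$ large enough that $\delta<1/4$. For $x,y\in Q$, write
$$z=(x+y)/2,\qquad \Delta F=F(x)+F(y)-2F(z).$$
Let $e_i\in Q$ be the vertex given by $e_i(u)=u_i$. Then $\sum_ie_i=0$ and $p(\pm e_i)=\pm1$.

Define
$$\omega(x)=p(x)+p(-x),\qquad \chi(x)=\tfrac12\big(p(x)-p(-x)\big).$$
By (8), $0\le\omega\le2$ on $Q$. Applying (8) to $x+y$, to $(x+y)-x$ and to $(x+y)-y$ gives
$$-\epsilon\le\Delta p\le\min(\omega(x),\omega(y))+\epsilon .$$
The same bounds hold for the function $x\mapsto p(-x)$. Therefore
$$|\Delta\chi|\le\tfrac12\min(\omega(x),\omega(y))+\epsilon. \tag{10}$$

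We now add a correction supported where $\omega$ is small. Put
$$a(x)=p(1-x)=1+p(-x),\qquad b(x)=\min_i\|x-e_i\|_\infty .$$
On $Q$ we have $\omega\le a\le b\le2$. The middle inequality holds because $a$ is $1$-Lipschitz and vanishes at each $e_i$. Moreover,
$$\max(a(x),a(y))\le2a(z)\le a(x)+a(y)+\epsilon,\qquad b(x)\le2b(z). \tag{11}$$
The first inequality follows from the monotonicity of $p$, and the second from (8) applied to $-x,-y$. The last holds because $x-e_i$ and $y-e_i$ never have opposite signs in a coordinate.

Let $\eta(s)=\max(0,1-s/\delta)$ for $s\ge0$, and define
$$g(x)=\tfrac12\eta(a(x))+\tfrac12\eta(b(x)),\qquad \check g(x)=g(-x).$$
Note that $0\le g\le\eta\circ a\le1$. We claim that
$$-1\le\Delta g\le1+\delta/2. \tag{12}$$
Convexity gives $2\eta(s/2)\le1+\eta(s)$. Together with (11), this yields $2g(z)\le1+g(x)$, which proves the lower bound. For the upper bound, assume $a(x)\le a(y)$. Then $a(z)\le a(y)+\epsilon/2$, so
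$$2g(z)\ge\eta(a(z))\ge\eta(a(y))-\delta/2\ge g(y)-\delta/2 .$$
This proves (12). The same bounds hold for $\check g$.

Call $g$ *active* if it is nonzero at one of $x,y,z$, and similarly for $\check g$. Suppose that $g$ is active. Then (11) gives $\min(a(x),a(y))<2\delta$, which has two consequences.

- By (10), $|\Delta\chi|\le\delta+\epsilon$.
- By (11), $a(z)\le1+\delta+\epsilon/2$. Since $a(z)+a(-z)=2+\omega(z)\ge2$, we get $a(-z)>\delta$. Thus $\check g(z)=0$ and $\Delta\check g\ge0$.

The same statements hold with $g$ and $\check g$ interchanged.

Now consider the continuous function $f=\chi+g-\check g$. If neither $g$ nor $\check g$ is active, (10) gives $|\Delta f|\le1+\epsilon$. If exactly one is active, (12) gives $|\Delta g-\Delta\check g|\le1+\delta/2$. If both are active, the same bound holds, because $\Delta g$ and $\Delta\check g$ are both nonnegative. In the last two cases $|\Delta\chi|\le\delta+\epsilon$. Hence in all cases
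$$|\Delta f|\le1+3\delta .$$

On the other hand, $f(\pm e_i)=\pm2$, while every affine $L$ satisfies $\sum_i(L(e_i)-L(-e_i))=0$. So $f$ is at distance at least $2$ from the affine functions, and
$$w_2(|U|)\ge\frac2{1+3\delta}.$$
Adding dummy variables shows that $w_2(d)$ is nondecreasing in $d$. Letting $J\to\infty$ completes the proof of Theorem 2. ∎
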